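\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{MainThm}{Theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Mod}{\mathfrak{M}}
\newcommand{\GL}{\mathrm{GL}^+(2,\R)}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Area}{\operatorname{Area}}
\renewcommand{\Re}{\operatorname{Re}}
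\renewcommand{\Im}{\operatorname{Im}}

\title{Higher Rank Affine Manifolds in Hyperelliptic Loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the affine manifolds of rank at least two that consist of hyperelliptic translation surfaces, in every genus and for any number of zeros: each is a full locus of covers of a stratum of genus zero quadratic differentials. Together with a theorem of Eskin, Filip and Wright, this shows that each genus $g\geq 3$ contains only finitely many geometrically primitive hyperelliptic Teichm\"uller curves.
\end{abstract}

\tableofcontents

\section{Introduction}

A translation surface is a compact Riemann surface $X$ together with a non-zero holomorphic $1$-form $\omega$. The group $\GL$ acts on each stratum of such pairs. By \cite{EM,EMM,F2}, its orbit closures are algebraic varieties cut out by real linear equations in period coordinates, and they are called \emph{affine manifolds}. They were classified in genus two by McMullen \cite{Mc1}. The most direct generalization of genus two is the class of hyperelliptic surfaces, that is, of holonomy double covers of quadratic differentials on the sphere.

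In this paper we classify the orbit closures of hyperelliptic translation surfaces, apart from those of rank one. A consequence of the classification is the following.

\begin{MainThm}\label{thm:orbits}
Let $M=(X,\omega)$ be a translation surface of genus $g\geq 2$ with $X$ hyperelliptic. Then one of the following holds.
\begin{itemize}
\item[(a)] The orbit of $M$ is dense in the hyperelliptic locus that contains $M$.
\item[(b)] $M$ is a translation cover of a hyperelliptic surface of genus $r$, with $2\leq r<g$, that satisfies (a).
\item[(c)] The orbit closure of $M$ has rank one, and $M$ is completely periodic.
\end{itemize}
\end{MainThm}

The \emph{rank} of an affine manifold, defined by Wright \cite{W}, is half the dimension of the image of its tangent space in absolute cohomology. \emph{Higher rank} means rank at least two. Closed orbits, which correspond to Teichm\"uller curves, have rank one. They can be studied through the higher rank manifolds on which they accumulate, and this gives a second consequence. Recall that a translation surface is \emph{geometrically primitive} if it does not cover a translation surface of smaller genus.

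\begin{MainThm}\label{thm:finite}
In each genus, all but finitely many affine manifolds of hyperelliptic surfaces consist of translation covers of surfaces of genus one or two. In particular, for each $g\geq 3$, only finitely many Teichm\"uller curves are generated by geometrically primitive hyperelliptic translation surfaces of genus $g$.
\end{MainThm}

Mirzakhani conjectured that all higher rank affine manifolds come from covering constructions. This is true in genus three \cite{NW,ANW,AN1,AN2}, in full rank \cite{MW}, and in rank at least $g/2+1$ \cite{AW}, but it is false in general \cite{MMW,EMMW}. For hyperelliptic surfaces of arbitrary genus, the best previous results are due to Apisa. He proved the conjecture for genus zero quadratic differentials with one zero \cite{Ap1}, which correspond to the hyperelliptic components of strata, and then with two zeros \cite{Ap2}. In \cite{Ap2} he suggested that the bound on the number of zeros may be unnecessary. We prove that it is. Theorem~\ref{thm:finite} was known for the hyperelliptic components \cite{Ap1}; see also \cite{Mo}.

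Parts of our argument resemble the work of Aulicino and Nguyen \cite{AN2}, whose density result we use in rank two. They twist and collapse cylinders on a dense set of periodic surfaces, carry what they learn in the limit back to the interior, obtain a quotient map on an open set, and conclude with a dimension count. With arbitrarily many zeros, we can list neither the cylinder diagrams nor the limit surfaces. So we follow a single holomorphic function along the collapse, which requires no knowledge of the diagram (see Proposition~\ref{prop:collapse}). In rank two, this determines the order to which a second holomorphic $1$-form vanishes at the zeros of $\omega$.

The other ingredient is infinitesimal, and it suffices by itself in rank at least three. By a theorem of Filip, the tangent space of a rank $r$ affine manifold contains an $r$-dimensional space of holomorphic $1$-forms. We differentiate these forms and show that their ratios define the quotient map. The fact that the hyperelliptic involution eliminates the exact terms in such a computation (Lemma~\ref{lm:polar}) is a version of the vanishing of adjoint forms. Naranjo and Pirola \cite{NP} used that vanishing to study abelian varieties dominated by hyperelliptic Jacobians, and Lemma~\ref{lm:fiber} is close to the construction of rank one deformations in \cite{NP,BPZ}. The use of vanishing orders in rank two was suggested by the work of Yu and Zuo \cite{YZ} on Harder--Narasimhan filtrations over hyperelliptic Teichm\"uller curves.

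We do not list the finitely many exceptions in Theorem~\ref{thm:finite}. The proof relies on \cite{EFW} and is not effective.

\subsection{Statement of the Main Result}

Let $\cQ=\cQ(k_1,\dots,k_n)$, with $k_i\geq -1$ and $\sum k_i=-4$, be a stratum of quadratic differentials $(Y,q)$ on the sphere. A point of order zero is a \emph{marked point}. If $\cQ$ has no marked points, then the set of holonomy double covers of its elements is called a \emph{hyperelliptic locus}. Every hyperelliptic translation surface lies in exactly one such locus, and we identify affine manifolds in $\cQ$ with their images in that locus.

Suppose that $\varphi:Y\to Y_0$ is a branched cover of spheres and $q=\varphi^*q_0$. Mark the critical values of $\varphi$ that are not singularities of $q_0$, and let $\cQ_0$ be the stratum of $(Y_0,q_0)$. Every path in $\cQ_0$ starting at $(Y_0,q_0)$ lifts to a path of covers in $\cQ$. The closure of the set of all surfaces so obtained is a \emph{full locus of covers} of $\cQ_0$. The case $\deg\varphi=1$ gives $\cQ$ itself.

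\begin{theorem}\label{thm:main}
Let $\cM$ be an affine manifold of rank $r\geq 2$ in a stratum of genus zero quadratic differentials without marked points. Then $\cM$ is a full locus of covers of a genus zero stratum $\cQ_0$ whose holonomy double covers have genus $r$. Moreover, $\dim\cM=\dim\cQ_0$, and $\cM$ is defined by linear equations with rational coefficients.
\end{theorem}

\begin{corollary}\label{cor:every}
Every translation surface in $\cM$ is a translation cover of a hyperelliptic surface of genus $r$.
\end{corollary}

\begin{remark}
Theorem~\ref{thm:main} fails in rank one, because of the eigenform loci in genus two \cite{Mc1}. It fails for quadratic differentials of genus one, because of the gothic locus \cite{MMW}. The Prym curves of \cite{Mc2} show that Theorem~\ref{thm:finite} fails without hyperellipticity.
\end{remark}

Let us deduce the two theorems of the introduction. For Theorem~\ref{thm:orbits}, let $\cM$ be the orbit closure of $M$. If $\cM$ has rank one, then (c) holds by \cite[Th.~1.5]{W}. Otherwise, Theorem~\ref{thm:main} shows that the covers of surfaces in $\cQ_0$ form an invariant subset of $\cM$ with non-empty interior. Hence $M$ covers a surface $M_0\in\cQ_0$. The orbit closure of $M_0$ has dimension at least $\dim\cM=\dim\cQ_0$, so it is $\cQ_0$. We get (a) if the cover has degree one, and (b) otherwise.

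For Theorem~\ref{thm:finite}, we use \cite[Th.~1.5]{EFW}. It gives finitely many rank two affine manifolds $\cM_j$ in each genus with the following property: with finitely many exceptions, an affine manifold $\cN$ has rank one and either consists of torus covers or has codimension two in some $\cM_j$. Assume the latter, and assume that $\cN$ consists of hyperelliptic surfaces. The hyperelliptic surfaces in $\cM_j$ form an invariant subvariety, whose finitely many irreducible components are affine manifolds. If $\cN$ is not one of these components, then it lies in a component $\cM'$ of codimension at most one in $\cM_j$. The tangent space of $\cM'$ projects to a subspace of absolute cohomology of dimension at least three. So $\cM'$ has rank two, and Corollary~\ref{cor:every} applies.

\subsection{Outline}

Section~\ref{sec:prelim} recalls the results we need and sets up the differentiation of Abelian integrals. It also defines the map $x:Y\to\bP^1$ that will turn out to be the cover. The main task is to show that $q$ is a pullback under $x$.

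In Section~\ref{sec:three} we do this in rank at least three, using deformations supported on one fiber of $x$. Section~\ref{sec:collapse} contains the cylinder collapsing argument. Section~\ref{sec:two} treats rank two, which is the most delicate case. We split it into two subcases and defer one estimate to the appendix. Section~\ref{sec:count} contains the dimension count and completes the proof of Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\noindent\textbf{Strata in Genus Zero}: Let $(Y,q)\in\cQ$, where marked points are allowed. Let $S=\{s_1,\dots,s_n\}$ be the labeled set of zeros, poles and marked points. Let $M=(X,\omega)$ be the holonomy double cover, $\iota$ its involution, and $\Sigma\subset X$ the preimage of $S$. Since $Y$ is a sphere, $X$ has no non-zero $\iota$-invariant holomorphic $1$-form.

Period coordinates on $\cQ$ take values in the anti-invariant part $H$ of $H^1(X,\Sigma;\C)$. We write $\pr:H\to H^1(X;\C)$ for the natural surjection, and $[\alpha]\in H$ for the class of a holomorphic $1$-form $\alpha$. The map $(Y,q)\mapsto(Y,S)$ from $\cQ$ to the moduli space $\Mod_{0,n}$ is a $\C^*$-bundle, and the kernel of its derivative is $\C[\omega]$.

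\medskip
\noindent\textbf{Orbit Closures}: An affine manifold $\cM$ is immersed, and we always work on the source of the immersion. Locally it is an open subset of a subspace $T\subset H$ defined over $\R$. It contains a dense orbit, and its unit area locus carries an $\mathrm{SL}(2,\R)$-invariant probability measure of full support \cite{EM,EMM}.

\begin{theorem}[Filip {\cite{F1}, \cite[Sect.~4]{F2}}]\label{thm:filip}
Let $\cM$ be an affine manifold in a stratum without marked points. At every point of $\cM$, the space $\pr(T)$ is a Hodge substructure of $H^1(X;\C)$. If $\alpha$ is a holomorphic $1$-form with $\pr[\alpha]\in\pr(T)$, then $[\alpha]\in T$.
\end{theorem}

\begin{definition}
A \emph{Hodge chart} of rank $r$ is a contractible set $U\subset\cQ$ that period coordinates identify with an open subset of a subspace $T\subset H$, where $T$ is defined over $\R$, $\dim\pr(T)=2r$, and the space
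\[
V=\{\alpha\in H^0(X,K_X)\ :\ [\alpha]\in T\}
\]
has dimension $r$ at every point of $U$.
\end{definition}

By Theorem~\ref{thm:filip}, small balls in $\cM$ are Hodge charts. On a Hodge chart, $V$ is a holomorphic vector bundle, $\omega\in V$, and $\pr(T)=V\oplus\overline V$. To \emph{shrink} $U$ is to replace it by a ball contained in it. We shrink $U$ so that, for each $p\in\Sigma$, the minimal order of vanishing $e_p$ of $V$ at $p$ is constant. We fix a coordinate $y$ on $Y$ in which the $s_i$ are holomorphic functions $U\to\C$.

\medskip
\noindent\textbf{The Gauss Coordinate}: Let $r\geq2$, and let $\bK$ be the field of meromorphic functions on $U$. The ratios $\alpha/\omega$, for sections $\alpha$ of $V$, lie in $\bK(y)$. By L\"uroth's theorem, they generate a field $\bK(x)$ with $x\in\bK(y)$. After shrinking $U$, the map $x:Y\to\bP^1$ has constant degree, and the formulas expressing $x$ and the ratios in terms of each other specialize to every surface in $U$. Thus on each surface the ratios $\alpha/\omega$, $\alpha\in V$, generate $\C(x)$. We call $x$ a \emph{Gauss coordinate}. We also view it as a map $X\to\bP^1$, and we write
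\[
\omega=\nu\,dx .
\]
The differential $q$ is a pullback under $x$ if and only if $\nu^2\in\C(x)$. Over a small disc of regular values of $x$, the function $\nu$ has one \emph{branch} for each sheet of $X\to\bP^1$.

\begin{lemma}\label{lm:branches}
If the branches of $\nu$ over some disc are constant multiples of one another, and the sum of their squares is not identically zero, then $\nu^2\in\C(x)$.
\end{lemma}

\begin{proof}
The sum of the squares is the trace of $\nu^2$, so it lies in $\C(x)$. On any one sheet it is a non-zero constant multiple of $\nu^2$. The identity theorem extends this equality to $X$.
\end{proof}

\noindent\textbf{Integrals}: An \emph{integral} $G$ on $X$ consists of
\begin{itemize}
\item an anti-invariant meromorphic $1$-form $dG$ without residues, and
\item a germ of primitive $G_p$ of $dG$ at each $p\in\Sigma$, with $G_{\iota p}\circ\iota=-G_p$.
\end{itemize}
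It has a class $[G]\in H$. The value of $[G]$ on a path from $p$ to $p'$ is the constant obtained by continuing $G_p$ along the path and subtracting $G_{p'}$. So $[G]=0$ if and only if $G$ is an anti-invariant rational function on $X$.

A holomorphic $1$-form $\alpha$ defines the integral $F_\alpha$ with $dF_\alpha=\alpha$ whose germs vanish on $\Sigma$. It satisfies $[F_\alpha]=[\alpha]$. We set $u=F_\omega$.

For a holomorphic $1$-form $\beta$, let $\langle G,\beta\rangle$ be the sum of the residues of $G\beta$, computed with any local primitives of $dG$. By the Riemann bilinear relations, this is a fixed non-zero multiple of the cup product of $\pr[G]$ and $\beta$. For $0\neq\alpha\in V$, let
\[
\cG_\alpha=\{G\ :\ [G]\in T\text{ and }G\alpha\text{ has no poles}\}.
\]

\begin{lemma}\label{lm:polar}
If $G\in\cG_\alpha$ has a pole, then $\langle G,\beta\rangle\neq0$ for some $\beta\in V$. The polar parts of the elements of $\cG_\alpha$ form a space of dimension at most $r-1$.
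\end{lemma}

\begin{proof}
Suppose that $\langle G,\beta\rangle=0$ for all $\beta\in V$. Since $\pr[G]\in V\oplus\overline V$, we get $\pr[G]\in V$. Hence $dG=\beta_0+dh$, where $\beta_0\in V$ and $h$ is a rational function, which we may take to be anti-invariant. The function $h$ has the same polar parts as $G$. So $h\alpha$ is an invariant holomorphic $1$-form, and therefore $h=0$. This proves the first claim.

The pairing depends only on the polar part of $G$, and $\langle G,\alpha\rangle=0$. So the space of polar parts injects into the dual of $V/\C\alpha$.
\end{proof}

\noindent\textbf{Lifts}: Let $M\in U$ and $\xi\in T$. A \emph{lift} of $\xi$ is an operator
\[
D=\partial_\xi+R(y)\frac{\partial}{\partial y},\qquad R\in\C(y),
\]
where $\partial_\xi$ is the derivative along $\xi$ at fixed $y$. It sends a meromorphic function on the total space of the family, with no pole along $X$, to a meromorphic function on $X$. It acts on families of $1$-forms by $D(a\,db)=(Da)\,db+a\,d(Db)$. This action satisfies the Leibniz rule and commutes with $d$.

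Let $z$ be a local coordinate on the surfaces that depends holomorphically on the point of $U$. Then $D$ is the sum of the derivative along $\xi$ at fixed $z$ and the vector field $(Dz)\,\partial/\partial z$. The \emph{polar part} of $D$ is that of this vector field, and it does not depend on $z$. We say that $D$ is \emph{tangent to $\Sigma$} if $Dz=O(z)$ whenever $z$ is centered at a point of $\Sigma$.

If $G$ is a holomorphic family of integrals with poles only in $\Sigma$, then applying $D$ to local primitives gives an integral $DG$ on $X$.

\begin{lemma}\label{lm:lift}
\begin{itemize}
\item[(a)] We have $[DG]=\partial_\xi[G]$. In particular, if $[G]\in T$ throughout $U$, then $[DG]\in T$.
\item[(b)] Let $\alpha$ be a section of $V$ that is non-zero at $M$, and let $G$ be an integral on $X$ with $[G]=\partial_\xi[\alpha]$. Then there is a unique lift $D$ of $\xi$ with $DF_\alpha=G$.
\end{itemize}
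\end{lemma}

\begin{proof}
Cover a path by discs carrying primitives of $dG$ that vary holomorphically over $U$. The value of $[G]$ on the path is the sum of the differences of consecutive primitives. These differences are functions on $U$, on which $D$ acts as $\partial_\xi$. This gives (a).

In (b), the integral $G-\partial_\xi F_\alpha$ has class zero by (a), so it is an anti-invariant rational function $h$. The vector field $h/\alpha$ is invariant, and $D=\partial_\xi+h/\alpha$ is the unique solution.
\end{proof}

\section{Rank at Least Three}\label{sec:three}

The result of this section is the following.

\begin{proposition}\label{prop:three}
On every surface in a Hodge chart of rank $r\geq3$, we have $\nu^2\in\C(x)$.
\end{proposition}

We first produce deformations supported on a single fiber of $x$. This step also holds in rank two, and it will be used again in Section~\ref{sec:count}.

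\begin{lemma}\label{lm:fiber}
Let $U$ be a Hodge chart of rank $r\geq2$, and let $M\in U$. There are infinitely many regular values $t\in\C\setminus x(\Sigma)$ of $x:X\to\bP^1$ for which there exist a section $\alpha$ of $V$ and a lift $D$ of a vector in $T$ such that, on $M$,
\begin{itemize}
\item[(i)] $\alpha\neq0$, $\alpha$ vanishes on $x^{-1}(t)$, and $D\alpha\in V$;
\item[(ii)] $D$ is tangent to $\Sigma$;
\item[(iii)] $D$ has a pole, and all of its poles are simple and lie in $x^{-1}(t)$.
\end{itemize}
\end{lemma}

\begin{proof}
The map $X\to\bP(V^*)$ is the composition of $x$ with a map $\Gamma:\bP^1\to\bP(V^*)$ that is birational onto its image. The base points of $V$ lie in $\Sigma$, because $\omega\in V$. Let $B\subset\bP^1$ be any finite set that contains $\infty$, $x(\Sigma)$, the critical values of $x$, and the points where $\Gamma$ is not injective. It suffices to find a suitable $t$ outside $B$.

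A general $\alpha\in V$ vanishes to order exactly $e_p$ at each $p\in\Sigma$. Its other zeros are simple and form a set $Z=x^{-1}\{t_1,\dots,t_\delta\}$ with $t_i\notin B$. Extend $\alpha$ to a section of $V$.

The linear map $T\to T/V$ given by $\xi\mapsto\partial_\xi[\alpha]$ has a kernel $K$ of dimension at least $r$. For $\xi\in K$, write $\partial_\xi[\alpha]=[\alpha_\xi]$ with $\alpha_\xi\in V$. By Lemma~\ref{lm:lift}, there is a lift $D_\xi$, depending linearly on $\xi$, with
\[
D_\xi F_\alpha=F_{\alpha_\xi}.
\]
In a local coordinate $z$, this equation shows that $(D_\xi z)\,\alpha/dz$ is holomorphic. At $p\in\Sigma$ it shows that $(D_\xi z)\,\alpha/dz=O(z^{e_p+1})$. Hence $D_\xi$ is tangent to $\Sigma$, and its poles are simple and lie in $Z$.

Let $\cP$ be the space of polar parts of the $D_\xi$, for $\xi\in K$. If $D_\xi$ has no pole, then it trivializes the deformation of $(Y,S)$ to first order, so $\xi\in\C[\omega]$. Therefore
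\[
\dim\cP\geq r-1 .
\]
For any section $\beta$ of $V$, the integral $D_\xi F_\beta$ lies in $\cG_\alpha$. Its polar part is the product of $\beta$ with the polar part of $D_\xi$. By Lemma~\ref{lm:polar}, all of the spaces $\cP\beta$ lie in a single space of dimension at most $r-1$.

Choose $\beta_0\in V$ with no zero in $Z$. Then $\dim\cP\beta_0\geq r-1$, so $\cP\beta\subset\cP\beta_0$ for all $\beta\in V$. In other words, $\cP$ is stable under multiplication by the functions $\beta/\beta_0$ on $Z$. These functions are constant on the fibers $x^{-1}(t_i)$ and separate them. So $\cP$ is stable under multiplication by the indicator function of each fiber. Since $\cP\neq0$, it contains a non-zero element supported on one fiber.
\end{proof}

\subsection*{Proof of Proposition~\ref{prop:three}}

\begin{proof}
Take $t$, $\alpha$ and $D$ as in Lemma~\ref{lm:fiber}. Vanishing on $x^{-1}(t)$ is one linear condition on $V$. Since $r\geq3$, there is a section $\beta$ of $V$ that, on $M$, vanishes on $x^{-1}(t)$ and is independent of $\alpha$. By (ii) and (iii), the integral $DF_\beta$ has no poles. Its class lies in $T$, so $D\beta\in V$. Hence
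\[
D\Big(\frac\beta\alpha\Big)=\frac{D\beta}{\alpha}-\frac\beta\alpha\cdot\frac{D\alpha}{\alpha}\in\C(x).
\]
Over $U$ we have $\beta/\alpha=A(x)$, where $A$ is a rational function whose coefficients depend on the point of $U$, and $A$ is not constant on $M$. Thus $D(\beta/\alpha)=A'(x)\,Dx+(\partial_\xi A)(x)$, where $\xi$ is the vector lifted by $D$. It follows that $Dx\in\C(x)$.

The function $x$ is a local coordinate at each point of $x^{-1}(t)$. By (iii),
\begin{equation}\label{eq:Dx}
Dx=\frac{\kappa}{x-t}+O(1),\qquad\kappa\neq0,
\end{equation}
with the same $\kappa$ at every point of the fiber.

Since $Dx\in\C(x)$, we have $D(\omega/\alpha)\in\C(x)$. Writing $\omega=(\omega/\alpha)\alpha$, we get $D\omega\in\C(x)\,\omega$. But $D\omega=(D\nu)\,dx+\nu\,d(Dx)$, so $D\nu/\nu\in\C(x)$. Near a point $p\in x^{-1}(t)$, the function $\nu$ is holomorphic and non-zero, and \eqref{eq:Dx} gives
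\[
\frac{D\nu}{\nu}=\frac{\kappa}{x-t}\cdot\frac{d\log\nu}{dx}(p)+O(1).
\]
Therefore the rational function $d\log\nu/dx$ is constant on $x^{-1}(t)$. This holds for infinitely many $t$, so $d\log\nu/dx$ equals its average over the fibers of $x$. It thus lies in $\C(x)$, and the branches of $\nu$ are constant multiples of one another.

Finally, the integral $Du$ lies in $\cG_\alpha$ and has polar part $\kappa\nu(p)/(x-t)$ at each $p\in x^{-1}(t)$. By Lemma~\ref{lm:polar}, there is $\eta\in V$ with
\[
0\neq\langle Du,\eta\rangle=\kappa\,\frac\eta\omega(t)\sum_{p\in x^{-1}(t)}\nu(p)^2 .
\]
We conclude by Lemma~\ref{lm:branches}.
\end{proof}

\section{Collapsing Cylinders}\label{sec:collapse}

In rank two, the forms in $V$ that vanish on a given fiber span only a line, and the argument above is not available. We replace it with a global statement. Let $\ell(M)$ be the length of the shortest saddle connection of $M$, where all points of $\Sigma$ count as singularities.

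\begin{proposition}\label{prop:collapse}
Let $\Psi$ be a holomorphic function on an affine manifold $\cM\subset\cQ$. Assume that there are constants $k,A,C\geq0$ such that
\begin{itemize}
\item[(a)] $|\Psi(X,t\omega)|=|t|^k\,|\Psi(X,\omega)|$ for all $t\in\C^*$;
\item[(b)] $|\Psi(M)|\leq C\,\ell(M)^{-A}$ whenever $M$ has area one.
\end{itemize}
If $k>0$, then $\Psi=0$. If $k=0$, then $\Psi$ is constant.
\end{proposition}

We use two known results. The first is that periodic surfaces are dense in $\cM$. Indeed, $\cM$ contains one by \cite{SW}, and Aulicino and Nguyen \cite[Sect.~2]{AN2} show that a cylinder diagram that occurs in $\cM$ occurs on a dense subset. The second is the non-divergence of horocycles.

\begin{theorem}[{Minsky--Weiss \cite[Th.~6.3]{MinW}}]\label{thm:MW}
There are constants $C_0,a,\rho>0$, depending only on the stratum, with the following property. Let $(M_s)_{s\in J}$ be a horocycle segment of unit area surfaces such that every saddle connection has length at least $\rho$ for some $s\in J$. Then for all $\delta>0$,
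\[
|\{s\in J:\ell(M_s)<\delta\}|\leq C_0\,\delta^{a}\,|J| .
\]
\end{theorem}

\subsection*{Proof of Proposition~\ref{prop:collapse}}

\begin{proof}
Fix $\varepsilon>0$ with $\varepsilon A<a$ and $\varepsilon(k+A)<2$. Let $M\in\cM$ be horizontally periodic of area one. For $\tau=s+ih$ with $h>0$, let $M_\tau$ be obtained by shearing all horizontal cylinders by $s$ and multiplying their heights by $h$. Its period coordinates are $[\Re\omega]+\tau[\Im\omega]$, so $\Psi(M_\tau)$ is holomorphic in $\tau$. We have $M_i=M$, and the cylinders collapse as $h\to0$.

Let $\widehat M_\tau$ be $M_\tau$ rescaled to area one. Since $M_\tau$ has area $h$,
\begin{equation}\label{eq:psi}
|\Psi(M_\tau)|\leq C\,h^{k/2}\,\ell(\widehat M_\tau)^{-A}.
\end{equation}
Let $\ell_0$ be the minimum of the lengths of the horizontal saddle connections and the heights of the horizontal cylinders of $M$. A saddle connection is horizontal or crosses a cylinder, so $\ell(M_\tau)\geq\ell_0\min(1,h)$.

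Fix $0<h\leq1/2$. By \eqref{eq:psi}, the subharmonic function $|\Psi(M_\tau)|^\varepsilon$ is $O\big((\Im\tau)^{\varepsilon(k+A)/2}\big)$ on the half-plane $\Im\tau\geq h$. This growth is sublinear. By the Phragm\'en--Lindel\"of principle, the function is at most the Poisson integral of its boundary values. Evaluating at $\tau=i$ gives
\begin{equation}\label{eq:poisson}
|\Psi(M)|^\varepsilon\leq\int_\R|\Psi(M_{s+ih})|^\varepsilon\,\frac{ds}{1+s^2}.
\end{equation}

As $s$ runs over an interval $I$ of length one, $\widehat M_{s+ih}$ runs over a horocycle segment at constant speed. A saddle connection with holonomy $(b_1,b_2)$ on $M$ has horizontal holonomy $(b_1+sb_2)/\sqrt h$ on $\widehat M_{s+ih}$. Either $b_2=0$ and $|b_1|\geq\ell_0$, or $|b_2|\geq\ell_0$. In both cases its length is at least $\ell_0/(2\sqrt h)$ for some $s\in I$. So for small $h$, Theorem~\ref{thm:MW} applies to every such $I$. Since $\varepsilon A<a$, it gives
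\[
\int_I\ell(\widehat M_{s+ih})^{-\varepsilon A}\,ds\leq C_1,
\]
where $C_1$ does not depend on $I$, $h$ or $M$. Together with \eqref{eq:psi} and \eqref{eq:poisson}, this yields
\[
|\Psi(M)|^\varepsilon\leq C_2\,h^{\varepsilon k/2}\qquad\text{for all small }h,
\]
where $C_2$ does not depend on $M$. Periodic surfaces are dense, and by (a) we may rotate and rescale them. Hence $\Psi=0$ if $k>0$, and $\Psi$ is bounded if $k=0$.

Let $k=0$. Then $t\mapsto\Psi(X,t\omega)$ is holomorphic with constant modulus, so $\Psi$ is invariant under scaling. For $M\in\cM$ and $|\zeta|<1$, let $M^\zeta$ be the surface in the orbit of $M$ given by the form $\omega+\zeta\overline\omega$. The function $\Psi(M^\zeta)$ is holomorphic in $\zeta$. By the mean value property, the average of $|\Psi(M^\zeta)-\Psi(M)|^2$ over a circle centered at $0$ equals the average of $|\Psi(M^\zeta)|^2-|\Psi(M)|^2$. The latter has integral zero against the invariant probability measure. This measure has full support, so $\Psi(M^\zeta)=\Psi(M)$ for all $M$ and $\zeta$. Thus $\Psi$ is $\GL$-invariant, and it is constant because $\cM$ has a dense orbit.
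\end{proof}

\section{Rank Two}\label{sec:two}

Throughout this section, $\cM$ is a rank two affine manifold in a genus zero stratum without marked points. We will prove the following.

\begin{proposition}\label{prop:two}
There is a Hodge chart $U$, open in $\cM$, such that $\nu^2\in\C(x)$ on every surface in $U$.
\end{proposition}

Let $U$ be a small ball in $\cM$. Choose a section $\gamma$ such that $(\omega,\gamma)$ is a frame of $V$, and set
\[
F=F_\gamma,\qquad f=\gamma/\omega .
\]
We take $x=f$ as the Gauss coordinate. The condition $\nu^2\in\C(f)$ does not depend on the choice of $\gamma$.

Let $m_p$ be the order of $\omega$ at $p\in\Sigma$. Choose a coordinate $z$ at $p$, holomorphic over $U$, in which $u=z^{m_p+1}$. We write $u^s$ for $z^{(m_p+1)s}$, and a prime for $d/du$, so that $F'=f$. Germs at $p$ are Laurent series in $z$ whose coefficients are holomorphic functions on $U$. The \emph{exponent} of a germ is the least $s$ for which the coefficient of $u^s$ is not identically zero. An integral with class in $T$ belongs to $\cG_\omega$ if and only if it has no poles outside $\Sigma$ and has exponent greater than $-1$ at each point of $\Sigma$.

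Write the expansion of $F$ at $p$ as
\[
F=c_p\,u^{\theta_p}+\text{higher terms},\qquad\theta_p>0,
\]
and shrink $U$ so that no $c_p$ has a zero. The set of poles of $f$ is
\[
P=\{p\in\Sigma:\theta_p<1\},
\]
and it is not empty. Let $\theta=\min_p\theta_p$. We distinguish two cases:
\begin{itemize}
\item Case 2.I) $\theta\geq1/2$;
\item Case 2.II) $\theta<1/2$.
\end{itemize}

Let $E$ be a holomorphic family of integrals with classes in $T$ and poles only in $\Sigma$. Then $[E]$ is a vector field on $U$. Since $\partial_\xi[\omega]=\xi$, Lemma~\ref{lm:lift} gives at each point a unique lift $D_E$ of $[E]$ with $D_Eu=E$. It varies holomorphically and has no poles outside $\Sigma$. Near $p\in\Sigma$,
\begin{equation}\label{eq:DE}
D_E=\partial_E+E\,\frac{d}{du},
\end{equation}
where $\partial_E$ differentiates the coefficients of a series along $[E]$. The operator $\partial_E$ does not decrease exponents. We set
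\[
G=D_FF=FF'+\partial_FF .
\]
At a point $p\in P$,
\begin{equation}\label{eq:G}
G=\theta_p\,c_p^2\,u^{2\theta_p-1}+\text{higher terms}.
\end{equation}
At the other points of $\Sigma$, the exponent of $G$ is at least $1$. So $G\in\cG_\omega$.

Let $\cR$ be the space of integrals $v$ with $dv=0$ and $[v]\in T$. Its elements are tuples of constants $(v_p)_{p\in\Sigma}$, and it is identified with $T\cap\ker\pr$. In particular, $\cR$ does not depend on the point of $U$, and it is stable under complex conjugation. For $v\in\cR$, the integral $D_vF=vF'+\partial_vF$ lies in $\cG_\omega$. At $p\in P$,
\begin{equation}\label{eq:rel}
D_vF=\theta_p\,c_p\,v_p\,u^{\theta_p-1}+\text{higher terms}.
\end{equation}

\begin{lemma}\label{lm:nopole}
The polar parts of the elements of $\cG_\omega$ form a space of dimension at most one. An element of $\cG_\omega$ without poles can be written uniquely as $v+\lambda F+\mu u$, with $v\in\cR$ and $\lambda,\mu\in\C$.
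\end{lemma}

\begin{proof}
The first claim is Lemma~\ref{lm:polar}. If $E\in\cG_\omega$ has no poles, then $dE$ is a holomorphic form with absolute class in $V\oplus\overline V$. So $dE=\lambda\gamma+\mu\omega$, and $E-\lambda F-\mu u\in\cR$.
\end{proof}

For a holomorphic family, $v$, $\lambda$ and $\mu$ are holomorphic functions on $U$. In both cases we will verify the hypotheses of the next lemma.

\begin{lemma}\label{lm:criterion}
Assume that $\theta\in\{1/2,1/3\}$, and set $d=2/(1-\theta)$. Assume also that
\begin{itemize}
\item[(a)] for every $p\in P$, we have $\theta_p=\theta$ and $c_p$ is constant on $U$;
\item[(b)] $\sum_{p\in P}(m_p+1)\,c_p^d\neq0$;
\item[(c)] $D_Ff=Q(f)$, where $Q$ is a quadratic polynomial with holomorphic coefficients on $U$, whose leading coefficient $Q_2$ is a non-zero constant.
\end{itemize}
Then $\nu^2\in\C(f)$ on every surface in $U$.
\end{lemma}

\begin{proof}
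Near $f=\infty$, each $p\in P$ contributes $(1-\theta)(m_p+1)$ branches of $\nu=du/df$. They are Puiseux series in $1/f$ with holomorphic coefficients on $U$. Since $f=\theta c_pu^{\theta-1}+\cdots$, we have $u^2=(\theta c_p/f)^d+\cdots$. Hence on these branches
\[
\nu^2=\frac{d^2}{4}\,\theta^d\,c_p^d\,f^{-d-2}+\cdots .
\]
By (b), the sum of the squares of the branches is non-zero on every surface.

From $D_Fu=F$ we get $D_F\omega=f\omega$. By (c), this says that
\[
D_F\nu=\Big(f-\frac{dQ}{df}\Big)\nu .
\]
So the ratio $\sigma$ of any two branches satisfies
\[
\partial\sigma+Q(f)\,\frac{d\sigma}{df}=0,
\]
where $\partial$ differentiates the coefficients of the series in $1/f$ along $[F]$.

By (a), the leading term of $\sigma$ is a constant independent of the point of $U$. Suppose that $\sigma$ has a next term $\sigma_sf^{-s}$, with $s>0$ and $\sigma_s\not\equiv0$. Then $\partial\sigma=O(f^{-s})$, whereas $Q(f)\,d\sigma/df$ begins with $-sQ_2\sigma_sf^{1-s}$. This is a contradiction. So $\sigma$ is constant, and Lemma~\ref{lm:branches} applies.
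\end{proof}

\subsection{Case 2.I)}

This is the case that occurs for covers of the stratum $\mathcal{H}(1,1)$.

\begin{proposition}\label{prop:I}
If $\theta\geq1/2$, then $\gamma$ can be chosen so that the hypotheses of Lemma~\ref{lm:criterion} hold with $\theta=1/2$.
\end{proposition}

\begin{proof}
Fix $p_0\in P$, and rescale $\gamma$ so that $c_{p_0}=1$. By \eqref{eq:G}, the integral $G$ has no poles. Lemma~\ref{lm:nopole} gives
\begin{equation}\label{eq:I}
G=v+\lambda F+\mu u .
\end{equation}
At $p\in P$, the exponent $2\theta_p-1$ of $G$ is smaller than $\theta_p$ and smaller than $1$. So the leading term of $G$ must be the constant $v_p$. This means that
\[
\theta_p=\tfrac12\quad\text{and}\quad c_p^2=2v_p\qquad\text{for all }p\in P .
\]

By \eqref{eq:rel}, the polar part of $D_{v'}F$ determines the restriction to $P$ of any $v'\in\cR$. By Lemma~\ref{lm:nopole}, these restrictions form a subspace of $\C^P$ of dimension at most one. This subspace is defined over $\R$ and does not depend on the point of $U$. It contains the vector $(c_p^2)_{p\in P}$, whose $p_0$-coordinate is $1$. Hence each $c_p^2$ is a non-zero real constant. This gives (a). It also gives (b), because $d=4$ and $c_p^4>0$.

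Finally, $G'=f^2+D_Ff$. Differentiating \eqref{eq:I} with respect to $u$ gives $D_Ff=-f^2+\lambda f+\mu$, which is (c).
\end{proof}

\subsection{Case 2.II)}

This is the case that occurs for covers of the stratum $\mathcal{H}(2)$.

\begin{proposition}\label{prop:II}
If $\theta<1/2$, then $\gamma$ can be chosen so that the hypotheses of Lemma~\ref{lm:criterion} hold with $\theta=1/3$.
\end{proposition}

Let $P_0=\{p\in P:\theta_p=\theta\}$. By \eqref{eq:G}, the integral $G$ has a pole on every surface in $U$. Since $\langle G,\omega\rangle=0$, Lemma~\ref{lm:polar} shows that
\begin{equation}\label{eq:Theta}
\Theta=\langle G,\gamma\rangle=\sum_{p\in P}\Res_p\big(F\,(F')^2\,du\big)
\end{equation}
has no zero on $U$. The exponents of $F(F')^2$ are at least $3\theta-2$, and only the exponent $-1$ contributes a residue. Hence $\theta\leq1/3$. We obtain the reverse inequality by collapsing cylinders.

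Fix $p\in P_0$, and keep the number $\theta$ fixed. We define a function $\Phi_p$ on all of $\cM$. Put $w=z^2$ if $\iota p=p$, and $w=z$ otherwise. Then $w$ is a local coordinate on $Y$, and $u^{2\theta}=w^j$ for a positive integer $j$. Let $\psi:Y\to\bP^1$ be the isomorphism with $\psi=1/w+O(w)$. Since $2\theta<1$, the form
\[
\beta=\psi^j\,\omega
\]
is holomorphic on $X$. Let $\Pi$ be the projection of $H^1(X;\C)$ onto $\pr(T)$ along its symplectic complement. This projection is locally constant on $\cM$. By Theorem~\ref{thm:filip}, it restricts on holomorphic forms to the $L^2$-orthogonal projection onto $V$. Define
\[
\Phi_p=\text{the coefficient of }u^\theta\text{ in }F_{\Pi\beta}\text{ at }p .
\]
This is locally a holomorphic function on $\cM$. Changing $z$, changing the sign of $\omega$, or replacing $p$ by $\iota p$ multiplies it by a root of unity of bounded order. So some power $\Phi_p^N$ is a single-valued holomorphic function on $\cM$.

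\begin{lemma}\label{lm:estimate}
We have $|\Phi_p(X,t\omega)|=|t|^{1-3\theta}|\Phi_p(X,\omega)|$. There is a constant $C$ such that $|\Phi_p(M)|\leq C\,\ell(M)^{-3\theta}$ for every $M\in\cM$ of area one.
\end{lemma}

\begin{proof}
See Appendix~\ref{sec:appendix}.
\end{proof}

\begin{lemma}\label{lm:third}
We have $\theta=1/3$, and $c_p^3/\Theta$ is constant on $U$ for each $p\in P_0$.
\end{lemma}

\begin{proof}
On $U$, write $\Pi\beta=a\gamma+b\omega$, so that $\Phi_p=a\,c_p$. Since $\pr[G]\in\pr(T)$,
\[
\langle G,\beta\rangle=\langle G,\Pi\beta\rangle=a\,\Theta .
\]
The form $G\beta$ has poles only at $p$ and $\iota p$. By \eqref{eq:G} and symmetry, its residue at each is $(m_p+1)\theta c_p^2$. Hence $\Phi_p$ is a non-zero constant multiple of $c_p^3/\Theta$. In particular, it is not identically zero.

By Lemma~\ref{lm:estimate}, Proposition~\ref{prop:collapse} applies to $\Phi_p^N$ with $k=N(1-3\theta)\geq0$. It shows that $k=0$ and that $\Phi_p^N$ is constant.
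\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:II}]
By Lemma~\ref{lm:third}, we can rescale $\gamma$ so that $c_p$ is constant for every $p\in P_0$. Consider the integral
\[
E=D_GF+D_FG=(FG)'+\partial_GF+\partial_FG .
\]
Its class lies in $T$, and it has no poles outside $\Sigma$. Since every $\theta_p$ is at least $1/3$, the germs of $FG$ are holomorphic and those of $G$ have exponent at least $-1/3$. So all exponents of $E$ are greater than $-1$, and $E\in\cG_\omega$. Since $G$ has a pole, Lemma~\ref{lm:nopole} gives
\begin{equation}\label{eq:E}
E=\kappa G+v+\lambda F+\mu u,
\end{equation}
where $\kappa,\lambda,\mu$ and $v\in\cR$ depend holomorphically on the point of $U$.

We compute the leading term of $E$ at $p\in P_0$. Write $F=c_pu^{1/3}+a\,u^s+\cdots$, where $s$ is the exponent of $F-c_pu^{1/3}$. Since $c_p$ is constant,
\[
G=\tfrac13c_p^2\,u^{-1/3}+\big(s+\tfrac13\big)c_pa\,u^{s-2/3}+\cdots,
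\]
\[
FG=\tfrac13c_p^3+\big(s+\tfrac23\big)c_p^2a\,u^{s-1/3}+\cdots .
\]
For the same reason, $\partial_GF$ and $\partial_FG$ have exponent at least $s-2/3$. Therefore
\begin{equation}\label{eq:lead}
E=\big(s-\tfrac13\big)\big(s+\tfrac23\big)c_p^2\,a\,u^{s-4/3}+\text{higher terms}.
\end{equation}
If $F=c_pu^{1/3}$ exactly, we put $s=\infty$, and then $E=0$ at $p$.

\medskip
\noindent\underline{\em Claim 1:} {\em After adding a multiple of $\omega$ to $\gamma$, we have $\kappa=0$.}

The right side of \eqref{eq:E} has exponent at least $-1/3$. By \eqref{eq:lead}, we get $s\geq1$ at each $p\in P_0$. Let $b_p$ be the coefficient of $u$ in $F$ at $p$. Comparing the coefficients of $u^{-1/3}$ in \eqref{eq:E} gives
\[
\tfrac{10}{9}c_p^2\,b_p=\tfrac13c_p^2\,\kappa .
\]
So $b_p=3\kappa/10$ for every $p\in P_0$. Replace $\gamma$ by $\gamma-(3\kappa/10)\omega$. This does not change $P$, nor $\theta_p$ and $c_p$ for $p\in P$. So the computation above applies to the new $F$, $G$ and $E$. Now $b_p=0$, and hence $\kappa=0$.

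\medskip
\noindent\underline{\em Claim 2:} {\em Every element of $\cR$ vanishes on $P$.}

Suppose that $v'\in\cR$ has $v'_p\neq0$ for some $p\in P$. By \eqref{eq:rel}, the integral $D_{v'}F$ has a pole at $p$ with exponent $\theta_p-1$. This is smaller than the exponent $2\theta_p-1$ of $G$ at $p$. But by Lemma~\ref{lm:nopole}, the polar part of $D_{v'}F$ is a multiple of that of $G$, which is a contradiction.

\medskip
By the two claims and \eqref{eq:E}, the exponent of $E$ at each $p\in P$ is at least $\theta_p$. If $p\in P\setminus P_0$, then by \eqref{eq:G} the leading term of $E$ at $p$ is
\[
\theta_p(3\theta_p-1)\,c_p^3\,u^{3\theta_p-2}.
\]
This is impossible, since $3\theta_p-2<\theta_p$. Hence $P=P_0$, which proves (a). By \eqref{eq:Theta}, we have $\sum_{p\in P}(m_p+1)c_p^3=9\,\Theta\neq0$, which is (b).

At $p\in P$, formula \eqref{eq:lead} now gives $s-4/3\geq1/3$, that is,
\[
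F=c_p\,u^{1/3}+O(u^{5/3}).
\]
Consider the rational function
\[
D_Ff+2f^2=FF''+2(F')^2+\partial_FF' .
\]
At $p\in P$ the terms in $u^{-4/3}$ cancel, and all remaining terms are bounded. At $p\in\Sigma\setminus P$ we have $F=O(u)$, so all terms are bounded. There are no poles outside $\Sigma$. Thus $D_Ff+2f^2$ is constant on each surface, which proves (c).
\end{proof}

\subsection*{Proof of Proposition~\ref{prop:two}}

\begin{proof}
Apply Proposition~\ref{prop:I} or Proposition~\ref{prop:II}, and then Lemma~\ref{lm:criterion}.
\end{proof}

\section{The Dimension Count}\label{sec:count}

It remains to show that the base of the cover moves freely in its stratum, together with all of its branch points.

\begin{proposition}\label{prop:count}
Let $U$ be a Hodge chart of rank at least two in a genus zero stratum $\cQ$, possibly with marked points. If the Gauss coordinate $x:Y\to\bP^1$ has degree one, then $U$ is open in $\cQ$.
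\end{proposition}

\begin{proof}
We may take $x=y$. Fix $M\in U$, and let $t$ and $D=\partial_\xi+R(y)\,\partial/\partial y$ be as in Lemma~\ref{lm:fiber}. The vector field $R(y)\,\partial/\partial y$ on the sphere has a simple pole at $t$ and no other pole. So $R$ is the sum of $\kappa/(y-t)$, with $\kappa\neq0$, and a polynomial of degree at most two. Since $D$ is tangent to $\Sigma$, we have $\partial_\xi s_i=R(s_i)$.

The tangent space of $\Mod_{0,n}$ is the quotient of $\C^n$ by the values at the $s_i$ of polynomials of degree at most two. We have shown that the image of $T$ in it contains the class of
\[
\Big(\frac1{s_1-t},\dots,\frac1{s_n-t}\Big)
\]
for infinitely many $t$. These vectors span $\C^n$, because a non-zero function $\sum a_i/(s_i-t)$ has finitely many zeros. So $T$ surjects onto the tangent space of $\Mod_{0,n}$. It also contains the kernel $\C[\omega]$. Hence $T=H$.
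\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
By Propositions~\ref{prop:three} and~\ref{prop:two}, there is a Hodge chart $U$, open in $\cM$, on which $\nu^2\in\C(x)$. The function $\nu^2$ equals its average over the fibers of $x$, so $q_0=\nu^2\,dx^2$ is a holomorphic family of meromorphic quadratic differentials on $Y_0=\bP^1$. It satisfies $q=x^*q_0$.

Suppose that $x:Y\to Y_0$ has local degree $e$ at a point where $q$ has order $k$, and that $q_0$ has order $k_0$ at the image point. Then
\[
k+2=e(k_0+2).
\]
So $q_0$ has at most simple poles. Let $S_0$ be the union of $x(S)$ and the poles of $q_0$. The same formula shows that $S_0$ consists of the zeros and poles of $q_0$ and the critical values of $x$. After shrinking $U$, the surfaces $(Y_0,q_0,S_0)$ lie in a single stratum $\cQ_0$, and the family of covers is topologically trivial.

Let $(X_0,\omega_0)$ be the holonomy double cover of $(Y_0,q_0)$, and define $\Sigma_0$ and $H_0$ as in Section~\ref{sec:prelim}. The function field of $X_0$ is $\C(x,\nu)$. So there is a map $\pi:X\to X_0$ that commutes with the involutions and satisfies $\pi^*\omega_0=\omega$ and $\pi(\Sigma)\subset\Sigma_0$.

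We claim that $\pi^*:H_0\to H$ is injective. It is injective on absolute cohomology. An element of $H_0\cap\ker\pr$ is an anti-invariant function on $\Sigma_0$. Such a function vanishes over the poles of $q_0$, and every other point of $\Sigma_0$ has a preimage in $\Sigma$. This proves the claim.

Since $[\omega]=\pi^*[\omega_0]$ throughout $U$, we have $T=\pi^*T_0$ for a subspace $T_0\subset H_0$ defined over $\R$. The base surfaces form an open subset $U_0$ of $T_0$, and $\dim\pr(T_0)=2r$. Every $\alpha\in V$ is the pullback of the form $\alpha_0=(\alpha/\omega)\,\omega_0$ on $X_0$. This form is holomorphic because $\alpha$ is, and $[\alpha_0]\in T_0$ because $\pi^*$ is injective. So $U_0$ is a Hodge chart of rank $r$. Its Gauss coordinate is $x$, which has degree one on $Y_0$.

By Proposition~\ref{prop:count}, we have $T_0=H_0$. Therefore $X_0$ has genus $r$, the space $T=\pi^*H_0$ is defined over $\Q$, and
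\[
\dim\cM=\dim\cQ_0 .
\]

The lifts of paths in $\cQ_0$ define a holomorphic map from a connected covering space of $\cQ_0$ to $\cQ$. The preimage of the subvariety $\cM$ is an analytic set with non-empty interior, so the whole image lies in $\cM$. The image is invariant and contains $U$, so it contains a dense orbit of $\cM$. Hence $\cM$ is a full locus of covers of $\cQ_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:every}]
Any $(X,\omega)\in\cM$ is a limit of surfaces $(X^i,\omega^i)$ admitting translation covers $\pi_i:(X^i,\omega^i)\to(X_0^i,\omega_0^i)$ of a fixed degree, with $X_0^i$ hyperelliptic of genus $r\geq2$. By the Schwarz lemma, the maps $\pi_i$ are $1$-Lipschitz for the hyperbolic metrics. So the $X_0^i$ have bounded diameter and stay in a compact subset of moduli space. The forms $\omega_0^i$ have bounded area. A subsequence of the $\pi_i$ therefore converges to the required cover.
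\end{proof}

\appendix

\section{Proof of Lemma~\ref{lm:estimate}}\label{sec:appendix}

\begin{proof}
Replacing $\omega$ by $t\omega$ replaces $u$ by $tu$. Up to factors of modulus one, it multiplies $\psi^j$ by $|t|^{-2\theta}$ and $\beta$ by $|t|^{1-2\theta}$. It does not change $\Pi$. So the modulus of the coefficient of $u^\theta$ in $F_{\Pi\beta}$ is multiplied by $|t|^{1-3\theta}$.

Now let $M$ have area one, and put $\ell=\ell(M)$. Below, $C$ denotes constants that depend only on the stratum and on $\theta$. The flat disc $\Delta=\{|u|<\ell/2\}$ about $p$ is embedded in $X$, so $\ell\leq C$. If $\iota p\neq p$, then $\Delta$ is disjoint from $\iota\Delta$. In either case, $w$ identifies the image of $\Delta$ in $Y$ with a round disc.

We use a classical consequence of the area theorem \cite[Ch.~1]{Po}. If $\psi=1/w+O(w)$ is univalent on $|w|<\delta$, then the complement of its image lies in the closed disc of radius $2/\delta$ about $0$. Our $\psi$ is injective on all of $Y$. So $|\psi|\leq2/\delta$ at every point of $Y$ outside $\{|w|<\delta\}$, for each such disc contained in the image of $\Delta$. Since $|w|^j=|u|^{2\theta}$, we obtain
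\[
|\psi^j|\leq2^j\,|u|^{-2\theta}\ \text{ on }\Delta\cup\iota\Delta,
\qquad
|\psi^j|\leq2^j\,(\ell/2)^{-2\theta}\ \text{ elsewhere}.
\]
As $4\theta<2$, integrating against the flat area gives
\[
\|\beta\|^2\leq C\ell^{2-4\theta}+C\ell^{-4\theta}\Area(M)\leq C\ell^{-4\theta}.
\]

The forms $d(z^i)$ are mutually orthogonal in $L^2(\Delta)$, and $d(u^\theta)$ has norm a constant multiple of $\ell^\theta$. Since $\Pi$ is an orthogonal projection,
\[
|\Phi_p|\,\ell^{\theta}\leq C\,\|\Pi\beta\|\leq C\,\|\beta\|\leq C\,\ell^{-2\theta}.\qedhere
\]
\end{proof}

\end{document}
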